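\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}

\def\R{\mathbb R}
\def\la{\lambda}
\def\si{\sigma}
\def\om{\omega}
\def\D{\mathsf D}
\def\Ent{\mathsf H}
\def\EE{\mathbb E}
\def\PP{\mathbb P}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{note}[theorem]{Remark}

\begin{document}

\begin{center}
\textbf{ON THE SUM--PRODUCT EXPONENT FOR SETS OF REAL NUMBERS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
Annotation.
\end{center}

{\it \small
We show that every finite set $A\subset\R$ satisfies
$\max\{|A+A|,|AA|\}\gg |A|^{\frac43+c}$ for any fixed $c<\frac{32}{2709}=0.0118\ldots$
The best earlier range was $c<\frac1{303}=0.0033\ldots$
The same estimate holds with $A/A$ in place of $AA$.
It follows from a lower bound for the sum set which is stronger than Solymosi's whenever $|AA|\le |A|^{1.43}$.
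}

\bigskip
\section{Introduction}
\bigskip

For a finite set $A\subset\R$ with $|A|\ge2$ put
$$A+A=\{a+b : a,b\in A\},\qquad AA=\{ab : a,b\in A\},$$
$$A/A=\{a/b : a,b\in A,\ b\ne0\}.$$
Erd\H os and Szemer\'edi \cite{ES} asked how small $\max\{|A+A|,|AA|\}$ can be, and conjectured the answer $|A|^{2-o(1)}$. For real numbers this was disproved by Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}, and there are arbitrarily large sets for which the maximum is at most $|A|^{1.95835}$, see \cite{ZZW}. The strongest lower bounds start from the following result of Solymosi \cite{soly}. The notation $u\lesssim v$, or $v\gtrsim u$, means that $u\ll v\log^C|A|$ for an absolute constant $C$.

\begin{theorem}\label{t:sol}
Let $A\subset\R$ be finite and let $\Pi$ be either $AA$ or $A/A$. Then
\begin{equation}\label{f:sol}
|A+A|^2|\Pi|\gtrsim |A|^4 .
\end{equation}
\end{theorem}

This gives the sum--product exponent $4/3$. Konyagin and Shkredov \cite{KS1} were the first to go beyond it.

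\begin{theorem}\label{t:KS}
Let $A$ and $\Pi$ be as above, and let $|\Pi|\le K|A|$. Then
\begin{equation}\label{f:KS}
|A+A|\gtrsim \max\left\{|A|^{\frac{19}{12}}K^{-\frac56},\ |A|^{\frac{49}{32}}K^{-\frac{19}{32}}\right\}.
\end{equation}
Moreover, $\max\{|A+A|,|\Pi|\}\gg_c|A|^{\frac43+c}$ for every $c<\frac1{20598}$.
\end{theorem}

For $\Pi=AA$ the range of $c$ was enlarged in \cite{KS2} and \cite{RSS}, and then to $c<\frac5{5277}$ by Shakan \cite{Shakan}, to $c<\frac2{1167}$ by Rudnev and Stevens \cite{RS}, to $c<\frac2{951}$ by Bloom \cite{Bloom} and to $c<\frac{10}{4407}$ by Cushman \cite{Cushman}. The best result known to us is that of Zhang, Wang and Zeng \cite{ZWZ}.

\begin{theorem}\label{t:ZWZ}
Every finite $A\subset\R$ satisfies $|A+A|^{301}|AA|^{204}\gtrsim|A|^{675}$. Hence
$$\max\{|A+A|,|AA|\}\gtrsim |A|^{\frac43+\frac1{303}}=|A|^{1.33663\ldots}.$$
\end{theorem}

Our first result concerns sets with few products or few quotients. A sharper form of it is Theorem \ref{t:entropy} below.

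\begin{theorem}\label{t:main}
Let $A\subset\R$ be finite and let $\Pi$ be either $AA$ or $A/A$. Then
\begin{equation}\label{f:main}
|A+A|^{1596}\,|\Pi|^{1113}\gtrsim|A|^{3644}.
\end{equation}
In other words, $|\Pi|\le K|A|$ implies $|A+A|\gtrsim|A|^{\frac{2531}{1596}}K^{-\frac{53}{76}}$.
\end{theorem}

Up to logarithms, this is stronger than (\ref{f:sol}) for $K<|A|^{137/315}$ and stronger than (\ref{f:KS}) for all $K\le|A|^{1/2}$. (For bounded $K$ the better estimate $|A+A|\ge|A|^{8/5-o(1)}$ is known \cite{OSS}.) Since $1596+1113=2709$, inequality (\ref{f:main}) immediately gives a new sum--product exponent.

\begin{theorem}\label{t:sp}
Let $A\subset\R$ be finite and let $\Pi$ be either $AA$ or $A/A$. Then
$$\max\{|A+A|,|\Pi|\}\gtrsim|A|^{\frac43+\frac{32}{2709}}=|A|^{1.34514\ldots}.$$
\end{theorem}

Let us describe the argument informally, in the critical case $|A+A|=|\Pi|=|A|^{4/3}$. As in \cite{KS1}, we split the lines through the origin that meet $A\times A$ into groups of neighbours. Many vector sums inside a group coincide. This yields a homogeneous linear equation in three unknowns, each running over a fibre $A\cap\mu^{-1}A$ of size $|A|^{2/3}$, with about $|A|^{4/3}$ solutions. The ``few sums, many products'' principle of Elekes and Ruzsa \cite{ER}, in the form used in \cite{RS}, then shows that the fibres have small multiplicative energy.

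At this point the earlier proofs turn to a lower bound for sums of Szemer\'edi--Trotter sets. We use the equation a second time instead. Because the energy is small, few of its solutions are proportional, so division by one unknown gives about $|A|^{4/3}$ solutions of $x-y=1$ in dilates of $A/A$. If $A/A$ behaved like a multiplicative group, the Szemer\'edi--Trotter theorem, applied in the manner of Elekes \cite{Elekes}, would allow only $|A|^{8/9}$ of them. (Coincidences of ratios inside a group of lines were also bounded through incidences by Roche-Newton \cite{RN}, in a study of $(A+A)/(A+A)$.) In place of the missing group structure we multiply the equation by products of two, three and four random elements of $A$. The entropies of these products are controlled by a version of the Katz--Koester inclusion \cite{KK}.

\bigskip
\section{Definitions and preliminary results}
\bigskip

Until the proof of Theorem \ref{t:main}, $A$ is a set of $n$ \emph{positive} numbers, $n$ is sufficiently large, and a sign $\si\in\{1,-1\}$ is fixed. The value $\si=1$ corresponds to $AA$ and $\si=-1$ to $A/A$. Logarithms are natural. We write $u\approx v$ if $u\lesssim v\lesssim u$, and
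$$u\preceq v\quad\mbox{if}\quad u\le v+O(\log\log n).$$

All random variables take finitely many values. By $\Ent(X)$ and $\Ent(X|Y)$ we denote Shannon entropy and conditional entropy. We freely use the chain rule, the fact that conditioning does not increase entropy, and the bound $\Ent(X)\le\log m$ for a variable with $m$ values. We also need submodularity,
\begin{equation}\label{f:sub}
\Ent(Y)+\Ent(Y,Z,Z')\le\Ent(Y,Z)+\Ent(Y,Z'),
\end{equation}
and Gibbs' inequality: for every probability distribution $p$,
\begin{equation}\label{f:gibbs}
\Ent(Y)\le-\EE\log p(Y).
\end{equation}

Let $V,V'$ be nonnegative finitely supported functions on $(0,\infty)^2$. Put
$$F_V(s)=\sum_qV(q)V(sq),\qquad \D(V,V')=\sum_{s>0}F_V(s)F_{V'}(s),\qquad\D(V)=\D(V,V).$$
We identify a set with its indicator function. Thus for a set of points $Q$ the quantity $\D(Q)$ is the number of triples $(q,q',s)$ with $q,q',sq,sq'\in Q$. Expanding the square, one checks that for either value of $\si$
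\begin{equation}\label{f:D}
\D(V,V')=\sum_{\mu,\nu,r}\Big(\sum_{xy^\si=r}V(x,\mu x)V'(y,\nu y)\Big)^2 .
\end{equation}
The Cauchy--Schwarz inequality gives
\begin{equation}\label{f:D_CS}
\D(V,V')\le\D(V)^{1/2}\D(V')^{1/2}.
\end{equation}
The inner sum in (\ref{f:D}) is bilinear in $V,V'$. So the triangle inequality in $\ell^2$ gives $\D(\sum_jV_j)^{1/2}\le\sum_{j,k}\D(V_j,V_k)^{1/2}$, and by (\ref{f:D_CS})
\begin{equation}\label{f:D_4}
\D\Big(\sum_jV_j\Big)^{1/4}\le\sum_j\D(V_j)^{1/4}.
\end{equation}
If no line through the origin meets the supports of two different $V_j$, then $F_{\sum V_j}=\sum F_{V_j}$, and in this case
\begin{equation}\label{f:D_2}
\D\Big(\sum_jV_j\Big)^{1/2}\le\sum_j\D(V_j)^{1/2}.
\end{equation}

The next statement is the bound of Roche-Newton and Rudnev \cite[Proposition 4]{RNR} for rectangular quadruples, applied to the point set $Z\times Z$. An elementary argument is contained in the proof of \cite[Lemma 3]{RS}.

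\begin{theorem}\label{t:RNR}
For a finite nonempty $Z\subset\R$ the number of solutions of
$$(z_1-z_2)(z_3-z_4)=(z_5-z_6)(z_7-z_8)\ne0,\qquad z_1,\dots,z_8\in Z,$$
is $O(|Z|^6\log(2|Z|))$.
\end{theorem}

By the Szemer\'edi--Trotter theorem \cite{SzT}, $u$ points and $v$ lines in $\R^2$ have $O((uv)^{2/3}+u+v)$ incidences. We use it in the following form.

\begin{lemma}\label{l:ST}
Let $Y_1,\dots,Y_4$ be nonzero real random variables, each taking at most $n^6$ values, such that $Y_1/Y_2-Y_3/Y_4=1$. Then
$$3\Ent(Y_1,Y_2,Y_3,Y_4)\preceq2\sum_{j=1}^4\Ent(Y_j).$$
\end{lemma}
{\bf Proof of the lemma.}
Take finite sets $Z_1,\dots,Z_4\subset\R\setminus\{0\}$ and let $I$ be the number of solutions of $z_1/z_2-z_3/z_4=1$ with $z_j\in Z_j$. It is the number of incidences between the $u=|Z_1||Z_3|$ points $(z_1,z_3)$ and the $v=|Z_2||Z_4|$ distinct lines $x/z_2-y/z_4=1$. We claim that
\begin{equation}\label{f:I}
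I\ll(uv)^{2/3}=(|Z_1||Z_2||Z_3||Z_4|)^{2/3}.
\end{equation}
If $u\le v^2$ and $v\le u^2$, this is the Szemer\'edi--Trotter theorem. Any three coordinates of a solution determine the fourth, so $I\le\min\{vu^{1/2},uv^{1/2}\}$, and this gives (\ref{f:I}) in the other cases.

List the values of $Y_j$ in order of nonincreasing probability, and let $\rho_j$ be the position of $Y_j$ in the list. The value in position $\rho$ has probability at most $1/\rho$, so $\EE\log\rho_j\le\Ent(Y_j)$. The variable $K_j=\lceil\log_2\rho_j\rceil$ takes $O(\log n)$ values, and once it is known, $Y_j$ lies in a known set of size at most $2^{K_j}\le2\rho_j$. By (\ref{f:I}),
$$\Ent(Y_1,\dots,Y_4)\le\Ent(K_1,\dots,K_4)+\frac23\sum_j\EE\log\rho_j+O(1)\preceq\frac23\sum_j\Ent(Y_j).\qquad\Box$$

\bigskip

We now define the random point of $A\times A$ with which we shall work. Let $a,b$ be independent and uniform on $A$. Given $a$ and $b$, choose $(a',b')$ uniformly among the pairs in $A\times A$ with $a'(b')^\si=ab^\si$. Then $(a',b')$ is also uniform on $A\times A$, and every possible value of $(a,b,a',b')$ has probability at least $n^{-3}$. Put
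\begin{equation}\label{f:def}
\la=a'/a=(b/b')^\si,\quad h=\Ent(ab^\si),\quad\beta=2\log n-h,\quad\delta=\Ent(a|\la)-\beta .
\end{equation}
The second inequality below is our substitute for the Katz--Koester inclusion. Its proof is modelled on that of the entropy Balog--Szemer\'edi--Gowers lemma, see \cite[Lemma 3.3]{Tao} and \cite[Lemma A.2]{GGMT}.

\begin{lemma}\label{l:KK}
We have
\begin{equation}\label{f:energy}
\Ent(\la)+2\Ent(a|\la)\ge4\log n-h .
\end{equation}
Further, for every positive random variable $X$ independent of $(a,b,a',b')$,
\begin{equation}\label{f:KK}
\Ent(Xa|\la)+\Ent(Xab^\si)\le2\Ent(Xa)+\delta .
\end{equation}
\end{lemma}
{\bf Proof of the lemma.}
The pairs $(a,b)$ and $(a',b')$ are conditionally independent given $ab^\si$, so $\Ent(a,b,a',b')=4\log n-h$. The quadruple is determined by $(\la,a,b)$, whence
$$4\log n-h\le\Ent(\la)+\Ent(a|\la)+\Ent(b|\la).$$
Exchanging $(a,a')$ with $(b,b')$ preserves the joint distribution and replaces $\la$ by $\la^{-\si}$. Therefore $\Ent(b|\la)=\Ent(a|\la)$, and (\ref{f:energy}) follows.

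Put $Y=Xab^\si=Xa'(b')^\si$. Then
$$\Ent(Y,b)=\Ent(Y,b')=\Ent(Xa)+\log n .$$
The pair $(b,b')$ determines $\la$, and $(a,b,b')$ determines $a'$. Hence
\begin{align*}
\Ent(Y,b,b')=\Ent(Xa,b,b')&=\Ent(X,a,b,b')-\Ent(X|Xa,b,b')\\
&\ge\Ent(X)+4\log n-h-\Ent(X|Xa,\la).
\end{align*}
By the chain rule and independence, $\Ent(X|Xa,\la)=\Ent(X)+\Ent(a|\la)-\Ent(Xa|\la)$. Thus
$$\Ent(Y,b,b')\ge2\log n-\delta+\Ent(Xa|\la).$$
Now (\ref{f:KK}) is inequality (\ref{f:sub}) with $Z=b$ and $Z'=b'$. $\Box$

\bigskip
\section{The proof of the main results}
\bigskip

Call a nonempty set $P\subset A\times A$ \emph{$\tau$-regular} if each line through the origin that meets $P$ contains exactly $\tau$ of its points. For such a set let $S$ be the set of slopes of these lines, and put
$$B_\mu=\{x:(x,\mu x)\in P\}\quad(\mu\in S),\qquad L=\frac{|A+A|^2}{|S|\tau^2}.$$
All the geometry is contained in the next lemma. Its first part is an averaged form of an estimate from the proof of \cite[Proposition 1]{RS}, where single lines are treated and the loss is $L^8$.

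\begin{lemma}\label{l:main}
Suppose that $|A+A|\ge n^{6/5}$, and let $P\subset A\times A$ be $\tau$-regular.

\noindent{\rm (i)} There is $P'\subset P$ with $|P'|\gg|P|$ and $\D(P')\lesssim L^6|P|^2$.

\noindent{\rm (ii)} Let $X$ be a positive random variable with at most $n^4$ values. Let $\varphi$ be a number such that $\Ent(X\xi)\le\varphi$ for every $\mu\in S$ and every random element $\xi$ of $B_\mu$ independent of $X$. Then
$$6\log\tau\preceq23\log L+8\varphi-6\Ent(X).$$
\end{lemma}
{\bf Proof of the lemma.}
Two different lines give $\tau^2$ distinct vector sums of points of $P$. These sums belong to $(A+A)\times(A+A)$ and lie strictly between the two lines. Taking consecutive lines, we get $(|S|-1)\tau^2\le|A+A|^2$. Also $\tau\le|A+A|$, so $L\ge1/2$. Put $N=\lceil2000L\rceil$; then $1000\le N\ll L$.

Suppose first that $N>|S|$. Then $L^2\gg L|S|=|A+A|^2\tau^{-2}\ge n^{2/5}$, so $L\gg\tau^{1/5}$. Part (i) holds with $P'=P$, because $\D(P)\le\tau|P|^2$. In part (ii), a uniform $\xi$ shows that $\varphi\ge\max\{\Ent(X),\log\tau\}$. Hence $8\varphi-6\Ent(X)\ge2\log\tau$, which suffices since $23/5\ge4$. From now on $N\le|S|$.

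\smallskip
\emph{Coinciding sums.} Following \cite{KS1}, take $k=\lfloor|S|/N\rfloor\ge|S|/(2N)$ disjoint groups of $N$ consecutive slopes. For each group consider the sums of two points of $P$ on different lines of the group. Different groups give disjoint sets of sums. So at least $k/2$ groups give at most
$$2|A+A|^2/k\le4NL\tau^2\le N^2\tau^2/500$$
sums each. Call these groups good. Fix a good group, and let $Q$ be the set of the $N\tau$ points of $P$ on its lines.

By a representation of a vector we mean an unordered pair of points of $Q$, on different lines, whose sum is this vector. Call such a pair \emph{repeated} if its sum has another representation. The number of ordered pairs in $Q\times Q$ that do not form a repeated pair is at most
\begin{equation}\label{f:rare}
\frac{|Q|^2}N+\frac{2|Q|^2}{500}\le\frac{|Q|^2}{100}.
\end{equation}
For each vector with at least two representations, put them in a cyclic order. Let $\{q_1,q_2\}$ be one of them and $\{q_3,q_4\}$ the next one, and write $q_j=(x_j,\mu_jx_j)$. A vector has only one decomposition along two given directions, so $\{\mu_1,\mu_2\}\ne\{\mu_3,\mu_4\}$. We may therefore fix the labels so that $\mu_1\notin\{\mu_2,\mu_3,\mu_4\}$. This produces a family $\mathcal C$ of quadruples $(q_1,q_2,q_3,q_4)$ with $q_1+q_2=q_3+q_4$, in which every repeated pair occurs exactly once as $\{q_1,q_2\}$ and exactly once as $\{q_3,q_4\}$. By (\ref{f:rare}), $|\mathcal C|\ge0.495|Q|^2$.

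Call $\om=(\mu_1,\mu_3,\mu_4)$ the \emph{type} of the quadruple; the slope $\mu_2$ is left free. There are at most $N^3$ types. The linear form $\pi_\om(x,y)=y-\mu_1x$ vanishes at $q_1$. Hence the numbers $t_j=\pi_\om(q_j)=(\mu_j-\mu_1)x_j$ satisfy
\begin{equation}\label{f:three}
t_2=t_3+t_4,\qquad t_2t_3t_4\ne0 .
\end{equation}

\smallskip
\emph{Part} (i). Let $W_\om(q)$ be the number of quadruples in $\mathcal C$ of type $\om$ with $q_2=q$, and let $W=\sum_\om W_\om$. We have $W(q)\le|Q|$ and $\sum_qW(q)=|\mathcal C|$. Consequently the set
$$Q'=\{q\in Q:W(q)\ge|Q|/4\}$$
has at least $|Q|/5$ elements. Let $r_\om(t)$ be the number of ways to write $t=z-z'$ with $z\in(\mu_3-\mu_1)B_{\mu_3}$ and $z'\in(\mu_1-\mu_4)B_{\mu_4}$. A quadruple in $\mathcal C$ is determined by $(q_3,q_4)$, so (\ref{f:three}) gives
$$\sum_{q\,:\,\pi_\om(q)=t}W_\om(q)\le r_\om(t).$$
The form $\pi_\om$ does not vanish on the support of $W_\om$, and $\pi_\om(sq)=s\pi_\om(q)$. It follows that
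$$F_{W_\om}(s)\le\sum_{t\ne0}r_\om(t)r_\om(st).$$
Square this, sum over $s$, and apply Theorem \ref{t:RNR} to the union of the two dilates above, which has at most $2\tau$ elements. We obtain $\D(W_\om)\lesssim\tau^6$. The indicator of $Q'$ is at most $4W/(N\tau)$, so by (\ref{f:D_4})
\begin{equation}\label{f:DQ}
\D(Q')\lesssim(N\tau)^{-4}N^{12}\tau^6=N^8\tau^2=N^6|Q|^2 .
\end{equation}
Let $P'$ be the union of the sets $Q'$ over all good groups. Then $|P'|\ge|P|/20$, and (\ref{f:D_2}) gives $\D(P')^{1/2}\lesssim kN^4\tau\le N^3|P|$. This proves (i).

\smallskip
\emph{Part} (ii). We return to a single good group. For $q,q'\in Q'$ let $m(q,q')$ be the number of $s>0$ with $sq,sq'\in Q'$. The sum of these numbers is $\D(Q')$. So at most $|Q|^2/100$ ordered pairs have $m(q,q')>M$, where
$$M=100\,\D(Q')|Q|^{-2}\lesssim N^6 .$$
Since $|Q'|^2\ge|Q|^2/25$, estimate (\ref{f:rare}) shows that at least $|Q|^2/50$ ordered pairs from $Q'\times Q'$ are repeated and have $m(q,q')\le M$. Thus at least $|Q|^2/100$ quadruples in $\mathcal C$ satisfy $q_3,q_4\in Q'$ and $m(q_3,q_4)\le M$. At least $\tau^2/(100N)$ of them have the same type. Among these, quadruples with equal ratio $t_3/t_4$ have proportional pairs $(q_3,q_4)$, so each ratio occurs at most $M$ times. Keeping one quadruple for each ratio, we are left with $R$ quadruples, where
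\begin{equation}\label{f:R}
\tau^2N^{-7}\lesssim R\le n^2 .
\end{equation}

Choose one of them uniformly at random. Let $X'$ be a copy of $X$, with $X$, $X'$ and the chosen quadruple independent. Put
$$Y_1=Xt_2,\qquad Y_2=Xt_4,\qquad Y_3=X't_3,\qquad Y_4=X't_4 .$$
By (\ref{f:three}), these variables satisfy the assumptions of Lemma \ref{l:ST}. The ratio $Y_3/Y_4$ determines the quadruple, and then $Y_2$ and $Y_4$ determine $X$ and $X'$. Hence
$$\Ent(Y_1,Y_2,Y_3,Y_4)=\log R+2\Ent(X).$$
The slopes $\mu_1,\mu_3,\mu_4$ are constant, so each of $Y_2,Y_3,Y_4$ has entropy at most $\varphi$. The slope $\mu_2$ is random, and
$$\Ent(Y_1)\le\Ent(\mu_2)+\Ent(Xx_2|\mu_2)\le\log N+\varphi .$$
Lemma \ref{l:ST} now gives $3\log R+6\Ent(X)\preceq8\varphi+2\log N$. Together with (\ref{f:R}) and $N\ll L$ this proves (ii). $\Box$

\bigskip

Next we transfer the lemma from regular sets to the random point $(a,a')=(a,\la a)$. We keep the notation (\ref{f:def}) and put
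\begin{equation}\label{f:ell}
\ell=2\log|A+A|+h-4\log n .
\end{equation}
Let $(\tilde a,\tilde\la)$ be a copy of $(a,\la)$ independent of $(a,b,a',b')$.

\begin{proposition}\label{p:transfer}
Suppose that $|A+A|\ge n^{6/5}$. Then
\begin{equation}\label{f:G1}
2\Ent(a|\la)-6\ell\preceq\Ent(a\tilde a^\si|\la,\tilde\la).
\end{equation}
If $X$ is a positive random variable with at most $n^4$ values, independent of $(a,\la)$, then
\begin{equation}\label{f:G2}
6\Ent(a|\la)-23\ell\preceq8\Ent(Xa|\la)-6\Ent(X).
\end{equation}
\end{proposition}
{\bf Proof of the proposition.}
Let $\Omega\subset A\times A$ be the set of values of $(a,\la a)$, regarded as a probability space. For $q=(x,\mu x)\in\Omega$ put
$$f(q)=-\log\PP(\la=\mu),\qquad g(q)=-\log\PP(a=x\,|\,\la=\mu),$$
$$l(q)=2\log|A+A|-f(q)-2g(q).$$
Then $f,g\ge0$ and $f+g\le3\log n$. Also $\EE g=\Ent(a|\la)$, and $\EE l\le\ell$ by (\ref{f:energy}).

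We claim that every subset of $\Omega$ of probability $\gg(\log n)^{-2}$ contains, for some $\tau$, a $\tau$-regular set $P$ on which
\begin{equation}\label{f:reg}
e^f\approx|S|,\qquad e^g\approx\tau,\qquad\mbox{and hence}\qquad e^l\approx L .
\end{equation}
By the pigeonhole principle, pass to a subset on which $f\in[f_0,f_0+1)$ and $g\in[g_0,g_0+1)$. Its points have equal probabilities up to a constant factor. For a suitable power of two $\tau$, keep only the lines through the origin carrying between $\tau$ and $2\tau$ of these points, and keep exactly $\tau$ points on each. The resulting set $P$ has probability $\gtrsim1$, that is, $|S|\tau\gtrsim e^{f_0+g_0}$. On the other hand $|S|\ll e^{f_0}$ and $\tau\ll e^{g_0}$, because probabilities sum to at most one. This proves the claim.

\smallskip
\emph{Proof of} (\ref{f:G1}). By (\ref{f:reg}), the subset $P'\subset P$ given by Lemma \ref{l:main}(i) has probability $\gtrsim1$. Remove such subsets from $\Omega$ one after another, as long as the remainder has probability at least $1/\log n$. We obtain disjoint sets $P'_1,\dots,P'_m$ with $m\lesssim1$ and total probability greater than $1-1/\log n$. Let $S_j,\tau_j,L_j$ be the parameters of the regular set from which $P'_j$ was taken. Then (\ref{f:reg}) holds on $P'_j$ with these parameters, and
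$$\D(P'_j)^{1/2}\lesssim L_j^3|S_j|\tau_j .$$

Let $J$ be the index of the set $P'_j$ containing $(a,\la a)$, with $J=0$ if there is none. Define $\tilde J$ in the same way from $(\tilde a,\tilde\la)$. Let $p$ be the random variable equal to the conditional probability, given $(\la,\tilde\la)$, of the observed value of $(a\tilde a^\si,J,\tilde J)$. Then
\begin{equation}\label{f:p}
-\EE\log p=\Ent(a\tilde a^\si,J,\tilde J\,|\,\la,\tilde\la)\preceq\Ent(a\tilde a^\si|\la,\tilde\la).
\end{equation}
For $j,k\ge1$, formulas (\ref{f:reg}), (\ref{f:D}) and (\ref{f:D_CS}) give
\begin{align*}
\EE\big(p\,1_{J=j,\tilde J=k}\big)
&=\sum_{\mu,\nu}\PP(\la=\mu,\tilde\la=\nu)\sum_r\PP(a\tilde a^\si=r,J=j,\tilde J=k\,|\,\la=\mu,\tilde\la=\nu)^2\\
&\lesssim\frac{\D(P'_j,P'_k)}{|S_j||S_k|\tau_j^2\tau_k^2}\lesssim\frac{L_j^3L_k^3}{\tau_j\tau_k}.
\end{align*}
Let $\psi$ and $\tilde\psi$ be the values of $g-3l$ at the two random points; thus $e^\psi\approx\tau_jL_j^{-3}$ when $J=j\ge1$. Put $T=pe^{\psi+\tilde\psi}$ if $J,\tilde J\ge1$, and $T=1$ otherwise. Summing the last estimate over $j,k$, we get $\EE T\lesssim1$, so $\EE\log T\preceq0$ by Jensen's inequality. The event $J\tilde J=0$ has probability at most $2/\log n$, and on it $\log p+\psi+\tilde\psi\le O(\log n)$. Therefore $\EE\log p+2\EE\psi\preceq0$. As $\EE\psi\ge\Ent(a|\la)-3\ell$, this and (\ref{f:p}) give (\ref{f:G1}).

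\smallskip
\emph{Proof of} (\ref{f:G2}). Let $p_\mu$ be the distribution of $Xa$ conditioned on $\la=\mu$. For $q=(x,\mu x)\in\Omega$ put
$$\Phi(q)=-\sum_y\PP(X=y)\log p_\mu(yx),$$
where $y$ runs over the values of $X$. Then $\EE\Phi=\Ent(Xa|\la)$. Since $p_\mu(yx)\ge\PP(X=y)e^{-g(q)}$, we have $0\le\Phi\le\Ent(X)+g\le7\log n$. So the function
$$\Psi=6g-23l-8\Phi+6\Ent(X)$$
is $O(\log n)$ on $\Omega$, and it is enough to prove that $\EE\Psi\preceq0$.

Let $\theta$ be the largest value of $\Psi$ for which $\PP(\Psi\ge\theta)\ge1/\log n$. Then $\PP(\Psi>\theta)<1/\log n$, and hence $\EE\Psi\le\theta+O(1)$. For some number $\varphi$, the set where $\Psi\ge\theta$ and $\varphi-1<\Phi\le\varphi$ has probability $\gg(\log n)^{-2}$. Take a $\tau$-regular set $P$ inside it which satisfies (\ref{f:reg}). If $\xi$ is any random element of $B_\mu$ independent of $X$, then by (\ref{f:gibbs})
$$\Ent(X\xi)\le-\EE\log p_\mu(X\xi)=\EE\,\Phi(\xi,\mu\xi)\le\varphi .$$
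Thus Lemma \ref{l:main}(ii) applies. By (\ref{f:reg}) it says that $\Psi\preceq0$ on $P$. Hence $\theta\preceq0$, as required. $\Box$

\bigskip

Inequality (\ref{f:G2}) forces the entropy of $X$ to grow when $X$ is multiplied by an element of a fibre, whereas (\ref{f:KK}) limits this growth. Comparing the two, we obtain a form of Theorem \ref{t:main} with the entropy $h=\Ent(ab^\si)$ in place of $\log|\Pi|$.

\begin{theorem}\label{t:entropy}
Suppose that $|A+A|\ge n^{6/5}$. Then
$$3644\log n\preceq1596\log|A+A|+1113\,h .$$
\end{theorem}
{\bf Proof of the theorem.}
Let $a_1,\dots,a_5$ be uniform on $A$, independent of each other and of all the variables above. Put $X_1=a_1^\si$ and $X_{j+1}=(X_ja_{j+1})^\si$, and let
$$h_j=\Ent(X_j),\qquad k_j=\Ent(X_ja|\la).$$
Raising a variable to the power $\si$ does not change its entropy. Hence $h_2=h$, $\Ent(X_ja)=h_{j+1}$ and $\Ent(X_jab^\si)=h_{j+2}$. Recall that $\Ent(a|\la)=\beta+\delta$, and put
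$$d=3\beta-\tfrac{23}2\,\ell,\qquad y_j=d-h_j,\qquad z_j=d-k_j .$$
Inequality (\ref{f:G2}) for $X=X_j$, inequality (\ref{f:KK}) for $X=X_j$, and the trivial bound $k_j\le h_{j+1}$ become, respectively,
\begin{align}
4z_j&\preceq3y_j-3\delta&&(1\le j\le4),\label{f:a}\\
2y_{j+1}&\le z_j+y_{j+2}+\delta&&(1\le j\le3),\label{f:b}\\
y_{j+1}&\le z_j&&(1\le j\le4).\label{f:c}
\end{align}
Let $j\in\{2,3\}$. From (\ref{f:a}) and (\ref{f:b}) we get
\begin{equation}\label{f:d}
8y_{j+1}\preceq3y_j+4y_{j+2}+\delta .
\end{equation}
By (\ref{f:c}) and (\ref{f:a}), $4y_{j+2}\preceq3y_{j+1}-3\delta$. Therefore
\begin{equation}\label{f:e}
5y_{j+1}+2\delta\preceq3y_j .
\end{equation}
Five times (\ref{f:d}) with $j=2$, plus four times (\ref{f:e}) with $j=3$, gives
$$28y_3+3\delta\preceq15y_2 .$$
Eleven times this, plus four times (\ref{f:e}) with $j=2$, gives
\begin{equation}\label{f:upper}
41(8y_3+\delta)\preceq177y_2 .
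\end{equation}

We now bound $8y_3+\delta$ from below. Apply (\ref{f:KK}) to $X=\tilde a^\si$ conditioned on a value of $\tilde\la$, and average over this value:
$$\Ent(a\tilde a^\si|\la,\tilde\la)+\Ent(\tilde a^\si ab^\si|\tilde\la)\le2\Ent(\tilde a^\si a|\tilde\la)+\delta .$$
The variables $a^\si$ and $a^\si b$ are distributed as $X_1$ and $X_2$, and are independent of $(\tilde a,\tilde\la)$. So, raising to the power $\si$, we see that $\Ent(\tilde a^\si a|\tilde\la)=k_1$ and $\Ent(\tilde a^\si ab^\si|\tilde\la)=k_2$. By (\ref{f:b}) with $j=1$ we have $k_1\le2h_2-h_3+\delta$. Using (\ref{f:G1}), we arrive at
$$2\beta+2\delta-6\ell+k_2+2h_3\preceq4h_2+3\delta .$$
With $w=h-2\beta+6\ell$ this reads $3y_2\preceq w+z_2+2y_3+\delta$. Multiplying by four and applying (\ref{f:a}) with $j=2$, we get
\begin{equation}\label{f:lower}
9y_2\preceq4w+8y_3+\delta .
\end{equation}

Inequalities (\ref{f:upper}) and (\ref{f:lower}) give $369y_2\preceq164w+177y_2$, that is, $48y_2\preceq41w$. By the definitions of $y_2$ and $w$ this means
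$$226\beta\preceq89h+798\ell .$$
It remains to substitute $\beta=2\log n-h$ and (\ref{f:ell}). $\Box$

\bigskip

\noindent{\bf Proof of Theorems \ref{t:main} and \ref{t:sp}.}
Replace $A$ by the larger of the sets $A\cap(0,\infty)$ and $(-A)\cap(0,\infty)$. This keeps at least $(|A|-1)/2$ elements and does not increase $|A+A|$ or $|\Pi|$. So we may assume that $A$ consists of $n$ positive numbers, and that $n$ is large. If $|A+A|<n^{6/5}$, then by Theorem \ref{t:sol}
$$|A+A|^{1596}|\Pi|^{1113}=\big(|A+A|^2|\Pi|\big)^{1113}|A+A|^{-630}\gtrsim n^{4452-756}\ge n^{3644}.$$
Otherwise apply Theorem \ref{t:entropy}, with $\si=1$ for $\Pi=AA$ and $\si=-1$ for $\Pi=A/A$, and use $h\le\log|\Pi|$. This proves (\ref{f:main}). Theorem \ref{t:sp} follows, because $\frac{3644}{2709}=\frac43+\frac{32}{2709}$. $\Box$

\begin{note}
Little more can be gained from the purely multiplicative part of the argument. Even the inequality $y_2\preceq0$, in place of $48y_2\preceq41w$, would give only the exponent $104/77=1.3506\ldots$ The largest loss is the factor $N^6$ in (\ref{f:DQ}), which enters both parts of Lemma \ref{l:main}. We do not know the best possible power of $N$ there.
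\end{note}

\end{document}
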